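\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thmu}{Theorem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\IET}{\mathrm{IET}}
\newcommand{\Rec}{\mathrm{Rec}}
\newcommand{\term}[1]{\textbf{\emph{#1}}}

\title{A Family of Infinite Torsion Groups of Interval Exchange Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give three interval exchange maps of order two which generate an infinite torsion group of intermediate growth. This settles the problems of Burnside and Milnor for the group of interval exchanges, and for the group of rectangle exchanges in every dimension. The interval lengths come from a quartic PV number, and the proof rests on a renormalization scheme. We also obtain a simple group with the same two properties and, by composing renormalization steps into multistage schemes, uncountably many non-isomorphic examples.
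\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An \term{interval exchange map} is a bijection of $[0,1)$ which is a translation on each piece of a finite partition into intervals $[p,q)$. These maps form a group $\IET$. Using boxes in $[0,1)^d$ instead of intervals gives the group $\Rec_d$ of \term{rectangle exchange maps}.

A group is a \term{torsion group} if all of its elements have finite order. The \term{growth function} of a finitely generated group counts the products of at most $\ell$ generators and their inverses. The growth is \term{intermediate} if this function is subexponential but is not bounded by a polynomial. We ask whether $\IET$ contains an infinite finitely generated torsion group (Burnside's problem for $\IET$), and whether it contains a group of intermediate growth (Milnor's problem for $\IET$). Our examples are built from one kind of involution.

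\begin{defn}
A \term{region} in an oriented circle $S$ is a non-empty finite union $E$ of arcs $[p,q)$. Closing up the gaps between the arcs turns $E$ into an oriented circle. The \term{half-turn} $h_E$ rotates this circle by half of its length, and fixes $S\setminus E$.
\end{defn}

Let $\lambda=2.1069\ldots$ be the positive root of $t^4-2t^3-1$. It is a \term{PV number}, since the other three roots lie in the open unit disk. Put $\theta=1/\lambda$, so that $\theta^4=1-2\theta$, and set
\begin{equation}\label{eq:PV}
x_i=\theta^i,\qquad u_i=\frac{\theta^{i+3}}{2(1-\theta^3)}\qquad (i=1,2,3).
\end{equation}
Cut the circle $S=[0,1)$ into nine consecutive intervals of lengths
\[
3u_1,\ x_1,\ u_1,\qquad 3u_2,\ x_2,\ u_2,\qquad 3u_3,\ x_3,\ u_3 .
\]
Let $X_i$ be the middle interval of the $i$-th triple, and let $C_i$ be the union of its two neighbors. Define
\begin{equation}\label{eq:gens}
a=h_S,\qquad b_j=\prod_{i\ne j}h_{X_i}h_{C_i}\qquad (j=1,2,3).
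\end{equation}
These are involutions in $\IET$, and $\{1,b_1,b_2,b_3\}$ is a Klein four-group.

\subsection{Main Results}

\begin{thm}\label{thm:main}
The subgroup $\langle a,b_1,b_2\rangle$ of $\IET$ is an infinite torsion group of intermediate growth. Its growth function is at most $\exp(K\ell^{0.92})$ for some constant $K$.
\end{thm}

The example can be made simple, and it belongs to a large family.

\begin{thm}\label{thm:simple}
The group $\IET$ contains an infinite, finitely generated, simple torsion group of intermediate growth.
\end{thm}

\begin{thm}\label{thm:many}
The group $\IET$ contains uncountably many pairwise non-isomorphic infinite torsion groups of intermediate growth, each generated by three involutions.
\end{thm}

Since $\IET$ embeds in $\Rec_d$ by acting on the first coordinate, we get the following.

\begin{cor}
For every $d\ge1$, the group $\Rec_d$ contains an infinite, finitely generated, simple torsion group of intermediate growth.
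\end{cor}

The proofs are self-contained apart from two citations. Gromov's theorem rules out polynomial growth, and a theorem of Nekrashevych supplies simplicity and finite generation in Theorem \ref{thm:simple}.

\subsection{Background}

Golod found the first infinite finitely generated torsion groups, and Grigorchuk found the first groups of intermediate growth \cite{Gri}. It is natural to ask which transformation groups contain such examples. For $\IET$ this belongs to a circle of questions that began with Katok's question on free subgroups. Novak showed that $\IET$ has no distorted elements \cite{No}. Dahmani, Fujiwara and Guirardel showed that it has no infinite Kazhdan subgroups \cite{DFG1}, and studied its solvable subgroups \cite{DFG2}. See \cite{Go,GL} for recent work. The amenable simple groups of Juschenko and Monod \cite{JM} include subgroups of $\IET$, but these have exponential growth and elements of infinite order.

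The closest results come from symbolic dynamics. Matte Bon embedded Grigorchuk groups in topological full groups of minimal subshifts \cite{MB}. Nekrashevych constructed the first simple groups of intermediate growth by cutting one generator of a dihedral action into fragments \cite{N1}. Cornulier and Lacourte used his method to find an infinite finitely generated torsion group in $\Rec_3$ \cite{CL}. To our knowledge, Burnside's problem has remained open for $\IET$ and $\Rec_2$, and Milnor's problem has remained open for $\IET$.

Nekrashevych's argument needs three orbit segments which agree, and are mirror symmetric, except at their central edges. In dimension three these are supplied by different octants at a corner of the partition. A point of an interval has only two sides, so we have to look elsewhere. We find the three segments at three separate places on the circle, and we prove that they exist by renormalization.

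This step resembles the method of Alevy, Kenyon and Yi \cite{AKY}. They attach exchange maps to PV numbers so that the first return to one tile is a rescaled copy of the map. They then multiply the matrices of these steps to obtain multistage schemes within one combinatorial type. We do the same for the nine intervals above, although we do not need their cut-and-project description of the orbits.

Several ideas are borrowed. Products of half-turns go back to Arnoux and Yoccoz \cite{AY}, and our long move is the induction of Arnoux and Rauzy \cite{AR}. We found the nine intervals by walking around a tree associated to a substitution, as in Bressaud and Jullian \cite{BJ}. Section \ref{sec:torsion} adapts the four-sheeted cover of \cite{N1}, the counting of traverses of Bartholdi, Nekrashevych and Zheng \cite{BNZ}, and the inverted orbits of Bartholdi and Erschler \cite{BE}. The main new ingredient is the family of configurations in Section \ref{sec:config}, together with its short move.

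\section{Constructing groups from half-turns}\label{sec:config}

\subsection{Definition}

\begin{defn}
A \term{configuration} with lengths $(x,u)\in\mathbb R^3_{>0}\times\mathbb R^3_{>0}$ is an oriented circle $S$ cut into three arcs $B_1,B_2,B_3$. Each $B_i$ is cut into three arcs of lengths $3u_i,x_i,u_i$, in this order or in the reverse order. The middle arc is $X_i$, and the union of the outer two is $C_i$. We call $X_i$ and $C_i$ the \term{tiles} of \term{index} $i$.
\end{defn}

The length of $S$ is $L=\sum_i(x_i+4u_i)$. Formula \eqref{eq:gens} defines $a,b_1,b_2,b_3$ for any configuration. Let $s$ be the product of the half-turns of all six tiles.

\begin{lem}\label{lem:sub}
If a region $E'\subset E$ is invariant under $h_E$, then $h_{E'}=h_E$ on $E'$.
\end{lem}

\begin{proof}
The points $p\in E'$ and $h_E(p)$ cut the circle $E$ into two arcs which are exchanged by $h_E$. Each arc therefore contains half of $E'$.
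\end{proof}

\subsection{Itineraries}

Let $\Gamma(S)$ be the following graph with vertex set $S$. Join $p$ to $a(p)$ by an edge labeled $a$, and join $p$ to $s(p)$ by an edge labeled by the tile containing $p$. Every vertex lies on two edges. The map $a$ always crosses the edge labeled $a$. The map $b_j$ crosses the tile edge, unless that tile has index $j$, in which case it stays put. So the orbits of $\langle a,b_1,b_2\rangle$ are the components of $\Gamma(S)$.

Let $(p_k)_{k\in\Z}$ be the path which uses the two kinds of edges alternately, with $p_0=p$ and $p_1=s(p)$. Let $e_k$ be the label of its edge from $p_k$ to $p_{k+1}$. The sequence $(e_k)$ is the \term{itinerary} of $p$. A word is \term{legal} if it occurs in an itinerary. The reversal $\bar w$ of a legal word $w$ is legal.

The \term{shadow} of a word or sequence is obtained by replacing $C_1,C_2,C_3$ with a single letter $C$. The letters $a,X_1,X_2,X_3$ are kept.

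\section{The renormalization scheme}

\subsection{The two moves}

For each index $i$ we define a \term{short move} $\sigma_i$ and a \term{long move} $\tau_i$. They are the substitutions
\begin{align*}
\sigma_i&:\quad a\mapsto X_i,\qquad X_i\mapsto aC_iaC_ia,\qquad E\mapsto aEa,\\
\tau_i&:\quad a\mapsto X_i,\qquad X_i\mapsto a,\qquad E\mapsto aEa,
\end{align*}
where $E$ runs over the five tiles other than $X_i$. The image of every letter is a palindrome.

Each move also has a non-negative matrix. It sends lengths $(x',u')$ with total $L'$ to the lengths $(x,u)$ given by
\begin{equation}\label{eq:matrix}
x_i=L',\qquad
u_i=\begin{cases}u_i'+x_i'/2&\text{for }\sigma_i,\\ u_i'&\text{for }\tau_i,\end{cases}
\qquad (x_j,u_j)=(x_j',u_j')\ \text{ for }j\ne i.
\end{equation}
The new total is $L=2L'+x_i'$ for $\sigma_i$, and $L=2L'-x_i'$ for $\tau_i$.

\begin{thm}\label{thm:renorm}
Let $\pi$ be $\sigma_i$ or $\tau_i$, and let positive lengths $(x,u)$ and $(x',u')$ be related by \eqref{eq:matrix}. Let $S$ be a configuration with lengths $(x,u)$. Then the tile $X_i$, closed up to a circle, carries a configuration $S'$ with lengths $(x',u')$ and the following property. The graph $\Gamma(S)$ is obtained from $\Gamma(S')$ by replacing every edge labeled $z$ with a path labeled $\pi(z)$.
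\end{thm}

In other words, the first return to $X_i$ of the walk along $\Gamma(S)$ is the walk along $\Gamma(S')$.

\begin{proof}
We drop the index $i$ from $X_i,C_i,x_i,u_i$ and put $r=x_i'/2$. Choose coordinates with $X=[0,x)$. We assume that $B_i=[-3u,x+u)$; the other order is handled by the mirror image of the computation.

We build the new configuration on the arc $W=a(X)$, closed up to a circle, and carry it to $X$ by $a$. The half-turn of $S'$ is then $h_X$. So the edges of $\Gamma(S')$ labeled $a$ are the edges of $\Gamma(S)$ labeled $X$. It remains to follow the path which leaves $p\in X$ along the edge to $q=a(p)\in W$.

\smallskip
\textbf{Case 1: $\pi=\sigma_i$.} Here $L=2x+2r$ and $0<r<u$. Thus $W=[x+r,L-r)$, and the complement of $X\cup W$ is the $a$-invariant region
\[
Z=[-r,0)\cup[x,x+r)\subset C .
\]
When $C$ is closed up, it has length $4u$ and $Z$ becomes a single arc. Hence
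\[
X':=h_C(Z)=[-2u-r,\,-2u+r).
\]
Since $r<u$, this arc lies in $C\cap W$. Put $C'=C\setminus(Z\cup X')$, and keep the four tiles whose index is not $i$. When $W$ is closed up, $B_i\cap W$ becomes one arc. It is made of the three pieces
\[
[-3u,-2u-r),\qquad X',\qquad [-2u+r,-r)\cup[x+r,x+u),
\]
whose lengths are $u-r$, $2r$ and $3(u-r)$. So we have a configuration with lengths $(x',u')$.

Suppose that $q$ lies in one of the four kept tiles or in $C'$. Its tile edge leads to its image under the half-turn of the new tile; for $C'$ this is Lemma \ref{lem:sub}. The next edge returns to $X$. The label of the path is $aEa$, where $E$ is the old tile containing $q$.

Suppose that $q\in X'$. The path visits $h_C(q)\in Z$, then $ah_C(q)\in Z$, then $h_Cah_C(q)\in X'$, and then returns to $X$. Its label is $aCaCa$. By Lemma \ref{lem:sub} we have $a=h_Z$ on $Z$, so $h_Cah_C=h_{X'}$ on $X'$, as required. These paths cover $W\cup Z$.

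\smallskip
\textbf{Case 2: $\pi=\tau_i$.} Here $L=2x-2r$ and $2r<x$. Thus $W=[x-r,L+r)$ and $X\cup W=S$. Put
\[
X'=X\cap W=[x-r,x)\cup[0,r),
\]
and keep the other five tiles. When $W$ is closed up, $X'$ becomes one arc of length $2r$ in the place of $X$. So we again have a configuration with lengths $(x',u')$.

If $q$ lies in a kept tile $E$, the path has label $aEa$ as before. If $q\in X'$, the path has already returned to $X$, and its label is $a$. This is the required edge, because $a=h_{X'}$ on $X'$ by Lemma \ref{lem:sub}.
\end{proof}

\subsection{The PV configuration}\label{sec:PV}

Define $x_i,u_i$ by \eqref{eq:PV} for all $i\ge1$. The identity $\theta^4=1-2\theta$ gives
\[
\sum_{i=1}^3(x_i+4u_i)=\frac{\theta-\theta^4}{1-\theta}+\frac{2\theta^4}{1-\theta}=1 .
\]
Replace $(x_1,u_1)$ by $(x_1',u_1')=(x_4,u_4)$ and keep the other lengths. Up to a cyclic shift of the indices, this multiplies all lengths by $\theta$. Hence $L'=\theta=x_1$. We also have $u_1-u_4=\theta^4/2=x_4/2$. So \eqref{eq:matrix} holds for $\sigma_1$.

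The PV configuration therefore admits the moves $\sigma_1,\sigma_2,\sigma_3,\sigma_1,\dots$ forever, and each move scales the lengths by $\theta$.

\section{Multistage configurations}

\subsection{Construction}

Let $\Omega$ be the set of sequences $\omega=(\pi_1,\pi_2,\dots)$ of moves in which $\sigma_1,\sigma_2,\sigma_3$ occur consecutively infinitely often. Call $\omega$ \term{eventually cyclic} if it ends in $\sigma_1,\sigma_2,\sigma_3,\sigma_1,\sigma_2,\sigma_3,\dots$.

Every $\omega\in\Omega$ is realized by a sequence of configurations. Indeed, apply the matrices of $\pi_n,\dots,\pi_1$ to a positive vector, normalize the result so that $L=1$, and let $n\to\infty$ along a diagonal subsequence. We obtain non-zero, non-negative length vectors at all stages, related by \eqref{eq:matrix}. At any stage, $x_i$ equals the total length just after the next move of index $i$, so it is positive. Then $u_i$ is positive too, because a later move is $\sigma_i$.

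Theorem \ref{thm:renorm} now gives configurations $S=S_0,S_1,S_2,\dots$. If $\omega$ is eventually cyclic, we use the lengths of Section \ref{sec:PV} for its tail. Let $G_\omega=\langle a,b_1,b_2\rangle$ be the group of $S_0$.

Put $\Pi_n=\pi_1\circ\dots\circ\pi_n$, with $\Pi_0$ the identity. Every itinerary of $S$ is, up to a shift, the image under $\Pi_n$ of an itinerary of $S_n$. So it is cut into \term{$n$-blocks} $\Pi_n(z)$. By compactness the same is true for limits of itineraries.

\subsection{Legal words}

Every move sends $C_j$ to $aC_ja$. By induction,
\begin{equation}\label{eq:pal}
\Pi_n(C_j)=\bar\rho_n\,C_j\,\rho_n,\qquad\text{where }\ \rho_n=\Pi_0(a)\Pi_1(a)\cdots\Pi_{n-1}(a).
\end{equation}
These three words are legal, and $\rho_n$ does not depend on $j$. They are the three orbit segments promised in the introduction.

\begin{lem}\label{lem:words}
Let $\omega\in\Omega$.
\begin{enumerate}
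\item The minimum length of an $n$-block tends to infinity.
\item For each $n$ there is $r_n$ such that every legal word of length $r_n$ contains $\Pi_n(aEa)$ for every tile $E$. Every legal word occurs infinitely often in every itinerary.
\item No itinerary has a periodic shadow. Every component of $\Gamma(S)$ is a bi-infinite line.
\item If $\omega$ is eventually cyclic, we can take $r_n\le K\lambda^n$. Moreover, for large $n$ the word $\rho_{n+6}$ contains $\Pi_n(C_j)$ for $j=1,2,3$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The minimum never decreases. It at least triples over two consecutive short moves.

(2) If $\pi_m$ has index $i$, then $X_i=\pi_m(a)$ occurs with bounded gaps at stage $m-1$. The image of $X_i$ under a move of another index contains $X_i$. So $X_i$ occurs with bounded gaps at every stage. Next, $\sigma_i(X_i)$ contains $C_i$, and the image of $C_i$ under any move contains $C_i$. So $C_i$ also occurs with bounded gaps at every stage. This gives $r_n$. By (1), any legal word lies in some $\Pi_n(aEa)$ once $n$ is large.

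(3) Let $\pi_1$ have index $i$. The occurrences of $X_i$ are exactly the $1$-blocks $\pi_1(a)$, and these alternate with the other $1$-blocks. So the shadow determines the decomposition into $1$-blocks. The shadow of $\pi_1(z)$ determines the shadow of $z$. By induction, the shadow determines the decomposition into $n$-blocks for every $n$. A period of the shadow would preserve all these decompositions, contrary to (1). A finite component would have a periodic itinerary.

(4) Let $m_n(a)$ be the length of $S_n$, and let $m_n(E)$ be the length of its tile $E$. Comparing \eqref{eq:matrix} with the substitutions shows that
\[
m_{n-1}(z)=\sum_{z'}\bigl(\text{number of letters $z$ in }\pi_n(z')\bigr)\,m_n(z').
\]
Hence $\sum_z|\Pi_n(z)|\,m_n(z)=\sum_z m_0(z)=2$. Every $m_n(z)$ is comparable to $\theta^n$, so $|\Pi_n(z)|=O(\lambda^n)$. The gaps in the proof of (2) are now bounded independently of $n$, which gives $r_n=O(\lambda^n)$.

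Finally let $k\in\{n+3,n+4,n+5\}$, and let $\pi_k=\sigma_i$. The word $\Pi_k(a)=\Pi_{k-1}(X_i)$ contains $\Pi_{k-3}(X_i)$. Since $\pi_{k-3}=\sigma_i$, that word contains $\Pi_{k-4}(aC_ia)=\Pi_{k-3}(C_i)$, which contains $\Pi_n(C_i)$. The three values of $k$ give the three indices.
\end{proof}

In particular $G_\omega$ has infinite orbits, so it is infinite.

\section{Torsion and growth}\label{sec:torsion}

Fix $\omega\in\Omega$. With Theorem \ref{thm:simple} in mind, we work with a class of maps larger than $G_\omega$.

\begin{defn}
A map $f:S\to S$ is \term{local of range $R$} if $f(p)=g_p(p)$, where $g_p$ is a word of length at most $R$ in $a,b_1,b_2,b_3$ which depends only on the shadow of the part $e_{-R}\cdots e_{R-1}$ of the itinerary of $p$.
\end{defn}

The generators $a,b_j$ are local. A local bijection is an interval exchange map, because finitely many entries of the itinerary are constant on each piece of a finite partition into regions.

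\begin{thm}\label{thm:local}
Let $\Sigma$ be a finite set of local bijections which is closed under inverses. Then $\Sigma$ generates a torsion group. If $\omega$ is eventually cyclic, the growth function of this group is at most $\exp(K\ell^{0.92})$ for some $K$.
\end{thm}

Let $R$ be a common range for the elements of $\Sigma$. In the next two subsections we fix a sequence $f_1,\dots,f_\ell$ in $\Sigma$. All constants are independent of this sequence and of $\ell$.

\subsection{Counting crossings}

View a legal word $w$ with $|w|>4R$ as a path with vertices $0,\dots,|w|$. Its \term{core} is $\{R,\dots,|w|-R\}$. The image of a core vertex under $f\in\Sigma$ is a vertex of $w$. It is the same for all occurrences of $w$ in $\Gamma(S)$.

A \term{crossing} of $w$ is a sequence of vertices $k_{t_0},\dots,k_{t_1}$ of $w$, where $0\le t_0<t_1\le\ell$, such that
\begin{enumerate}
\item $f_t(k_{t-1})=k_t$ for $t_0<t\le t_1$;
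\item $k_{t_0}$ is to the left of the core, $k_{t_1}$ is to the right of it, and all other terms are in the core.
\end{enumerate}
Each step has an endpoint in the core, and $\Sigma$ is closed under inverses. So this notion depends only on $w$. A crossing is determined by any one of its pairs $(t,k_t)$ with $k_t$ in the core. Let $N(w)$ be the number of crossings. Looking at the first core vertex gives $N(w)\le R\ell$.

If $v$ is a subword of $w$ with $|v|>4R$, then every crossing of $w$ contains a crossing of $v$. Different crossings of $w$ give different crossings of $v$. Therefore
\begin{equation}\label{eq:mono}
N(w)\le N(v).
\end{equation}

\begin{lem}\label{lem:klein}
If $|\rho_n|>4R$, then $\ \sum_{j=1}^3N(\bar\rho_nC_j\rho_n)\le 2N(\bar\rho_n)$.
\end{lem}

\begin{proof}
Write $\rho=\rho_n$ and $w_j=\bar\rho C_j\rho$, and let $V=\{1,b_1,b_2,b_3\}$. Take four copies of the path $\rho$, with vertices $(h,k)$ for $h\in V$ and $0\le k\le|\rho|$. We call $h$ the \term{sheet}. Recall that $\rho$ begins with $a$. Let the generators act along each copy according to its labels, and put $b_i(h,0)=(b_ih,0)$. This defines them at every vertex with $k<|\rho|$.

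Let $\varphi_j(h,k)$ be the vertex of $w_j$ at distance $k$ from the central edge, on the left if $h\in\{1,b_j\}$ and on the right otherwise. The map $\varphi_j$ commutes with the generators. Indeed, $b_j$ fixes the two ends of the central edge of $w_j$, while the other two $b_i$ exchange them.

The three words $w_j$ are palindromes with the same shadow. Hence, for $k\le|\rho|-R$, the word in the generators that $f\in\Sigma$ applies at $\varphi_j(h,k)$ depends on $k$ but not on $h$ or $j$. Use this word to define $f(h,k)$. Then $\varphi_j$ commutes with $f$ at these vertices, which are the vertices lying over the core of $w_j$.

Call $(t,k')$ an \term{entry} if $k'$ is a core vertex of $\bar\rho$ and $f_t^{-1}(k')$ lies to the left of the core. Every crossing of $\bar\rho$, or of a word $w_j$, begins with an entry. Lift an entry to sheet $1$, and apply $f_{t+1},f_{t+2},\dots$ until the trajectory leaves the set $\{k\le|\rho|-R\}$. If time runs out first, the entry begins no crossing of any $w_j$. Otherwise the trajectory leaves on some sheet $h$, and the entry begins a crossing of $w_j$ exactly when $h\notin\{1,b_j\}$. This holds for at most two values of $j$. If it holds for some $j$, then the entry also begins a crossing of $\bar\rho$. Summing over the entries proves the lemma.
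\end{proof}

For $r>4R$, let $\nu(r)$ be the supremum of $N(w)/\ell$ over all legal words $w$ of length $r$ and all sequences $f_1,\dots,f_\ell$. It is at most $R$, and it is non-increasing by \eqref{eq:mono}.

\begin{lem}\label{lem:decay}
We have $\nu(r)\to0$ as $r\to\infty$. If $\omega$ is eventually cyclic, then $\nu(r)=O(r^{-0.09})$.
\end{lem}

\begin{proof}
Suppose that a legal word $w$ contains all three words \eqref{eq:pal}, and that $|\rho_n|>4R$. By \eqref{eq:mono} and Lemma \ref{lem:klein},
\begin{equation}\label{eq:twothirds}
N(w)\le\tfrac23N(\bar\rho_n).
\end{equation}
With Lemma \ref{lem:words}(2) this gives $\nu(r_n)\le\frac23\nu(|\rho_n|)$. Both $r_n$ and $|\rho_n|$ tend to infinity, so the limit of $\nu$ is zero.

In the eventually cyclic case, Lemma \ref{lem:words}(4) lets us take $w=\bar\rho_{n+6}$ in \eqref{eq:twothirds}, since the words \eqref{eq:pal} are palindromes. So $N(\bar\rho_n)=O((2/3)^{n/6}\ell)$. Every legal word of length at least $K\lambda^n$ contains $\bar\rho_n$. Hence $\nu(r)=O(r^{-\gamma})$ with
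\[
\gamma=\frac{\log(3/2)}{6\log\lambda}.
\]
Since $\lambda<2.11$, we have $\gamma>0.09$.
\end{proof}

\subsection{Inverted orbits}

The \term{inverted orbit} of $p\in S$ is
\[
I(p)=\{q\in S:\ f_t\cdots f_1(q)=p\text{ for some }0\le t\le\ell\}.
\]

\begin{lem}\label{lem:inv}
For every $p\in S$ and $r>4R$ we have $|I(p)|\le 2r+1+2\nu(r)\ell$.
\end{lem}

\begin{proof}
The component of $p$ is a line. Consider the two paths of length $r$ which end at $p$, each read toward $p$. Together they have $2r+1$ vertices. The trajectory of any other point of $I(p)$ contains a crossing of one of these paths. Different points give different crossings, because the $f_t$ are bijections.
\end{proof}

\subsection{Proof of Theorems \ref{thm:local} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $f$ be a product of $m$ elements of $\Sigma$. Choose $r>4R$ with $\nu(r)\le1/(4m)$. Apply Lemma \ref{lem:inv} to the sequence of length $km$ which spells $f^k$. The points $p,f^{-1}(p),\dots,f^{-k}(p)$ lie in $I(p)$. If they are distinct, then
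\[
k+1\le 2r+1+k/2,
\]
so $k\le4r$. Every orbit of $f$ thus has at most $4r+1$ points, and $f$ has finite order.

Now let $\omega$ be eventually cyclic, and put $\beta=1/1.09<0.92$. Taking $r$ of order $\ell^\beta$ in Lemmas \ref{lem:decay} and \ref{lem:inv} gives $|I(p)|=O(\ell^\beta)$, uniformly in $p$.

Identify $S$ with $[0,1)$. Let $D$ be the finite set consisting of $0$ and the discontinuities of the elements of $\Sigma$. The product $f=f_\ell\cdots f_1$ is a translation near every point outside
\[
J=\bigcup_{p\in D}I(p).
\]
So $f$ is determined by the set $J$, which contains $0$, and by the restriction of $f$ to $J$. The set $J$ has $O(\ell^\beta)$ points. Each of them is within distance $R\ell$ of $D$ in $\Gamma(S)$, and $f$ moves it a distance at most $R\ell$. There are thus $O(\ell^2)$ possibilities for each pair $(q,f(q))$ with $q\in J$. The number of possible maps $f$ is at most $\exp(O(\ell^\beta\log\ell))$. Summing over the lengths up to $\ell$ gives the stated bound.
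\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Section \ref{sec:PV}, the group is $G_\omega$ for $\omega=(\sigma_1,\sigma_2,\sigma_3,\sigma_1,\dots)$. It is infinite by Lemma \ref{lem:words}(3). Theorem \ref{thm:local} shows that it is torsion and gives the upper bound on its growth.

A finitely generated group of polynomial growth is virtually nilpotent \cite{Gro}, and a finitely generated virtually nilpotent torsion group is finite. So the growth is not polynomial.
\end{proof}

\section{A simple group}

In this section $G$ is the group of Theorem \ref{thm:main}. Suppose that $G$ acts on a Cantor set $Y$. The \term{topological full group} consists of the homeomorphisms of $Y$ which agree near each point with an element of $G$. Suppose that $U$ is clopen and that $U,g_1U,g_2U$ are disjoint, where $g_1,g_2\in G$. Then the full group contains the element of order three which acts on these sets by $g_1$, $g_2g_1^{-1}$, $g_2^{-1}$ and fixes the rest of $Y$. Let $A$ be the subgroup generated by all such elements.

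\begin{thmu}[Nekrashevych \cite{N2}; see also \cite{N1}]
If a finitely generated group acts minimally and expansively on a Cantor set, then the associated group $A$ is simple and finitely generated.
\end{thmu}

Let $\widetilde Y$ be the closure of the set of itineraries in the product topology, and let $Y$ be the set of shadows of the elements of $\widetilde Y$. Write $y(p)\in Y$ for the shadow of the itinerary of $p$. The group $G$ acts continuously on $\widetilde Y$, compatibly with its action on $S$. The generator $a$ sends $(e_k)$ to $(e_{-2-k})$. The generator $b_j$ fixes $(e_k)$ if $e_0$ has index $j$, and otherwise sends it to $(e_{-k})$.

\begin{lem}\label{lem:Y}
The space $Y$ is a Cantor set, and the action of $G$ descends to a minimal expansive action on $Y$. If $g\in G$ fixes an open set $U\subset Y$ pointwise, then $g$ fixes every $p\in S$ with $y(p)\in U$.
\end{lem}

\begin{proof}
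Suppose that $e,e'\in\widetilde Y$ have the same shadow and that $e_0\ne e_0'$. As in the proof of Lemma \ref{lem:words}(3), the two sequences are cut into $1$-blocks at the same places. Two different $1$-blocks with the same shadow have the form $aC_ja$ and $aC_ka$. So position $0$ is the center of such a block in both sequences. The corresponding sequences at stage $1$ again have the same shadow, and they differ at the center.

By induction, position $0$ is the center of a block $\Pi_n(C_j)$ of $e$ for every $n$. The common shadow is therefore symmetric about $0$, and so $b_i(e)$ and $b_i(e')$ both have this shadow. When $e_0=e_0'$, it is clear that $b_i(e)$ and $b_i(e')$ have the same shadow. The same is always true for $a(e)$ and $a(e')$. Thus the action descends to $Y$. It is continuous because $Y$ is a quotient of the compact space $\widetilde Y$.

The group can move the origin to any vertex of a sequence. So the action is minimal by Lemma \ref{lem:words}(2). The space $Y$ is infinite by Lemma \ref{lem:words}(3), and hence it is a Cantor set.

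Given two sequences in $\widetilde Y$, some $b_j$ crosses the edge $e_0$ in both, because there are three indices. We can therefore move the two origins together to any position where the shadows differ. This proves expansiveness.

Finally, suppose that $y(p)\in U$ and $g(p)=p_k$ with $k\ne0$. A long central word of the itinerary of $p$ forces both of these facts. By Lemma \ref{lem:words}(2) this word recurs, so $y(p_n)=y(p_{n+k})$ for infinitely many even $n$. If $k$ is even, then $y(p)$ is periodic. If $k$ is odd, then $y(p)$ is symmetric about two different centers, and is again periodic. This contradicts Lemma \ref{lem:words}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Let $f$ be in the topological full group of $G$ on $Y$. Choose a finite clopen partition $\{U_k\}$ of $Y$ and elements $g_k\in G$ with $f=g_k$ on $U_k$. Define $\tilde f(p)=g_k(p)$ when $y(p)\in U_k$.

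By the last part of Lemma \ref{lem:Y}, the map $\tilde f$ does not depend on these choices. Hence $f\mapsto\tilde f$ respects composition, and each $\tilde f$ is a bijection. This homomorphism is injective because $y(S)$ is dense in $Y$. Each $\tilde f$ is local, since a clopen set is determined by finitely many letters of the shadow.

So $A$ embeds in $\IET$ as a group of local bijections. It is simple and finitely generated by Nekrashevych's theorem. It is infinite because it is transitive on each orbit of $G$ in $Y$. By Theorem \ref{thm:local} it is a torsion group of subexponential growth. Its growth is not polynomial, as in the proof of Theorem \ref{thm:main}.
\end{proof}

\section{Parameter space of multistage groups}

The set $\Omega$ is a dense $G_\delta$ in the space of all sequences of moves, so it is a Baire space. Let $F$ be the free group on $a,b_1,b_2$, and let $H_\omega$ be the kernel of $F\to G_\omega$.

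\begin{lem}\label{lem:cont}
For each $\ell$, the set of elements of $H_\omega$ of length at most $\ell$ is a locally constant function of $\omega\in\Omega$.
\end{lem}

\begin{proof}
The components of $\Gamma(S)$ are lines. So a word of length at most $\ell$ lies in $H_\omega$ exactly when it fixes the middle vertex of every legal word of length $2\ell$. Choose $n$ such that all $n$-blocks have length at least $2\ell$. The legal words of length $2\ell$ are then exactly the subwords of that length of the words $\Pi_n(aEa)$, where $E$ is a tile. These depend only on $\pi_1,\dots,\pi_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many}]
Every $G_\omega$ is an infinite torsion group, by Lemma \ref{lem:words}(3) and Theorem \ref{thm:local}. In particular its growth is not polynomial.

Let $\Omega_k$ be the set of $\omega$ for which some ball in $G_\omega$, of some radius $\ell\ge1$, has fewer than $e^{\ell/k}$ elements. This set is open by Lemma \ref{lem:cont}. It is dense, because it contains all eventually cyclic sequences. Growth functions are submultiplicative, so $G_\omega$ has intermediate growth for every $\omega$ in the dense $G_\delta$ set $\bigcap_k\Omega_k$.

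We claim that each level set of $\omega\mapsto H_\omega$ is nowhere dense. It is closed by Lemma \ref{lem:cont}. Suppose that it contains every $\omega\in\Omega$ which begins with $\pi_1,\dots,\pi_n$. In the word $\Pi_n(aX_1)$, replace each tile by one of $b_1,b_2$ which crosses it. Let $g\in F$ be the element which applies these letters in order. It has the same finite order $m$ in all of these groups $G_\omega$.

Now continue $\pi_1,\dots,\pi_n$ with $2m$ copies of the long move $\tau_1$, followed by any sequence in $\Omega$. The move $\tau_1$ exchanges $a$ and $X_1$. So by \eqref{eq:pal} the word $\Pi_n(aX_1)^m$ is legal. The element $g^m$ carries one end of an occurrence of this word to the other end. This contradicts $g^m=1$ and proves the claim.

By Baire's theorem, $H_\omega$ takes uncountably many values on $\bigcap_k\Omega_k$. A given finitely generated group is isomorphic to $F/H$ for at most countably many $H$. So these groups $G_\omega$ fall into uncountably many isomorphism classes.
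\end{proof}

\end{document}
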